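\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\vp{\varphi}
\def\mm{\mathfrak{m}}
\def\cB{\mathcal{B}}
\def\cP{\mathcal{P}}
\def\cU{\mathcal{U}}
\def\EE{\mathbb{E}}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Sifting for the least prime \\ with exponent 2.11}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} We prove that every reduced class modulo $q$ contains a prime $p\ll q^{2.11}$, and that from this point on the number of primes in the class has the expected order of magnitude. The recent zero-free half-plane for Dirichlet $L$-functions, combined with the best known density theorem, gives the exponent $7/3+\varepsilon$. We replace the density theorem by a sieve built on a truncation of Linnik's identity.
\footnote{key words: Linnik's constant, sieve, large values of Dirichlet polynomials}

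\section{\bf Introduction: The record so far}

For coprime integers $a$ and $q\ge 2$, let $p_{\min}(q,a)$ be the smallest prime congruent to $a$ modulo $q$. Linnik [L1] found an absolute constant $L$ for which
\begin{equation}\label{linnik}
p_{\min}(q,a)\ll q^L .
\end{equation}
Any $L>1$ is believed to be admissible, and any $L>2$ follows from the Riemann Hypothesis for Dirichlet $L$-functions.

For eighty years the chief difficulty lay with zeros very close to $s=1$. Heath-Brown [HB2] and Xylouris [X] studied these in great detail. Friedlander and Iwaniec [FI] showed that much of this analysis can be traded for a sieve which leads from primes to products of five primes, at the price of a very large exponent. Later proofs in the same spirit are in [MMT] and [G].

In 2026 the difficulty was removed by the theorem of [O] that no Dirichlet $L$-function vanishes for ${\rm Re}\,s>7/8$. Given such a half-plane, a density estimate
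$$\sum_{\chi\bmod q}N(\sigma,T,\chi)\ll (qT)^{A(1-\sigma)+\varepsilon}$$
and the explicit formula yield \eqref{linnik} for every $L>A$. Chen, Gupta and Li [CGL], extending the method of Guth and Maynard [GM], have $A=7/3$. For arbitrary moduli the position is therefore as follows.
\[
\begin{array}{lll}
L=75{,}744{,}000 & \text{Friedlander--Iwaniec} & \text{(sieve)}\\
L=350 & \text{Matom\"aki--Merikoski--Ter\"av\"ainen} & \text{(sieve)}\\
L=138 & \text{Granville} & \text{(sieve)}\\
L=5.5 & \text{Heath-Brown} & \text{(zeros)}\\
L=5 & \text{Xylouris} & \text{(zeros)}\\
L=7/3+\varepsilon & \text{[O] with [CGL]} & \text{(zeros)}
\end{array}
\]
For powers of a fixed prime, Banks and Shparlinski [BS] obtained $L=2.1115$ by way of a sieve theorem of Harman [H2].

In this paper we prove \eqref{linnik}, for all moduli, with
$$L=2.11 .$$
The full statement is Theorem 8.1. It rests on two recent preprints, [O] and [CGL]. What we take from them is stated in the Appendix. We do not reach the exponent $2+\varepsilon$, and the final remarks show where our argument stops.

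The plan of constructing a minorant for the primes, by dropping nonnegative terms which cannot be evaluated, is Harman's [H1]. Our problem is parallel to that of primes in short intervals. There the exponents $0.525$ of Baker, Harman and Pintz [BHP] and $0.52$ of Li [Li] correspond formally to $L=40/19$ and $L=25/12$. Those works depend on Watt's mean value theorem, for which we have no substitute for a general modulus, and on integrals in many dimensions.

We begin instead from Linnik's identity [L2], as Heath-Brown did in [HB1]. Cut off after four terms, it has a nonnegative remainder made of quintets, the objects which also drive [FI]. Our Lemma 4.2 is a version of Heath-Brown's lemma on products of three Dirichlet polynomials ([BHP, Lemma 9], [H1, Lemma 7.3]), sharpened by means of [CGL]. The main new step is Proposition 4.3. It shows that the large value estimates can fail us only if the small prime factors have nearly equal logarithms and the other factors lie close to a lattice. The exceptional sets are thin and explicit, and all the numerical work can be done by hand.

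\section{\bf Linnik's identity with a remainder}

Throughout, $x$ is large and
$$L=2.11,\quad \eta=L-2,\quad \gamma=0.2528,\quad Q=x^{1/L},\quad z=Q^{1/10},\quad Z=Q^{\gamma}.$$
We assume $q\le Q$ and $(a,q)=1$. Note that $\eta>7/64$ and $\gamma<\eta+1/7$. The {\sl size} of a number $m$ is $\|m\|=\log m/\log Q$.

Let $P(y)$ be the product of the primes below $y$, and let $\rho(m,y)$ be the indicator of $(m,P(y))=1$. Put $Y_y(m)=\rho(m,y)$ for $m>1$, and $Y_y(1)=0$. Let $s_k(j)$ be the number of surjections from $j$ objects onto $k$ objects.

\smallskip
{\bf Lemma 2.1:} {\sl For squarefree $n>z$ we have
\begin{equation}\label{ident}
{\bf 1}_{n\ {\rm prime}}=\sum_{k=1}^4\frac{(-1)^{k-1}}{k}Y_z^{*k}(n)+\sum_{p\mid n,\ p\ge z}Y_p^{*4}(n/p).
\end{equation}}

{\bf Proof:} Both sides vanish if $n$ has a prime factor below $z$. Otherwise let $n$ have $j$ prime factors. Then $Y_z^{*k}(n)=s_k(j)=k\bigl(s_k(j-1)+s_{k-1}(j-1)\bigr)$, so the first sum telescopes to $s_0(j-1)-s_4(j-1)$. In the second sum only the least prime factor of $n$ contributes, and it gives $s_4(j-1)$. Finally, $s_0(j-1)$ is $1$ for $j=1$ and $0$ otherwise.

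\smallskip
Write the right side of \eqref{ident} as $G+G_0+G_1$. Here $G$ is the first sum, $G_0$ is the part of the second sum with $p<Z$, and $G_1$ is the part with $p\ge Z$. These functions, and the minorants that we build from them, are bounded and are supported on integers free of primes below $z$.

Define the {\sl mass} of such a function $g$ by
$$\mm(g)=\lim_{x\to\infty}\frac{\log x}{x}\sum_{x<n\le 2x}g(n).$$
Thus $\mm(G)+\mm(G_0)+\mm(G_1)=1$. We say that $g$ is {\sl well distributed} if, for some $\kappa>0$ and uniformly in $q$ and $a$,
\begin{equation}\label{wd}
\sum_{\substack{x<n\le 2x\\ n\equiv a\,({\rm mod}\,q)}}g(n)=\frac1{\vp(q)}\sum_{x<n\le 2x}g(n)+O\Bigl(\frac{x^{1-\kappa}}q\Bigr).
\end{equation}
We shall see that $G$ is well distributed. The task is then to find well distributed functions $g_0$, $g_1$, with $g_0\le G_0$ and $g_1\le G_1$ on squarefree numbers, such that
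\begin{equation}\label{goal}
\mm(G_0-g_0)+\mm(G_1-g_1)<1 .
\end{equation}

\section{\bf Large values: critical configurations}

A {\sl configuration} is a finite list of {\sl factors} with sizes $\alpha_i>0$ of total $L$. Some of the factors are marked as {\sl smooth}. Suppose numbers $\delta_i$ are attached to the factors. For a collection $S$ of factors, with repetitions allowed, we write $\alpha(S)$ and $\delta(S)$ for the sums of the $\alpha_i$ and of the $\delta_i$ over $S$.

We call the configuration {\sl critical} if there are $0<r\le1$ and $\delta_i\ge0$, with $\sum\delta_i=2$, such that every collection with $\delta(S)<1$ satisfies
\begin{align}
\alpha(S)&\le 1-r+r\delta(S),\label{M}\\
2\alpha(S)&\le 1-r+3r\delta(S),\label{H}\\
\alpha(S)&\le \max\{\tfrac56,\ \tfrac12-r+2r\delta(S)\},\label{GM}
\end{align}
and every smooth factor satisfies
\begin{equation}\label{F}
2\alpha_i\le 1-r+2r\delta_i .
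\end{equation}
We now show that critical configurations are the only obstacle to \eqref{wd}.

\medskip
3.1 \, {\bf Separating the variables:}
\smallskip

A {\sl sieve sum} $g(n)$ counts factorizations $n=m_1\cdots m_k$, with $k\le7$, of the following kind. Each variable is either a prime in $[z,Q^{1/2}]$, or an integer $m_i\ge z$ with $\rho(m_i,y_i)=1$. Here $y_i$ is $z$, or $Z$, or one of the prime variables below $Z$. We allow finitely many side conditions. Each compares two prime variables, or compares the size of a product of some of the variables with a constant.

To {\sl open} a variable $m$ is to insert
$$\rho(m,y)=\sum_{ld=m,\ d\mid P(y)}\mu(d)$$
and then to split $d$ as follows. List its primes in decreasing order. Let $\pi_1$ be the first, and let $e_1$ be the product of as many of the following ones as is possible with $e_1\le z$. Let $\pi_2$ be the next prime, and continue in this way. Then
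$$d=\pi_1e_1\cdots\pi_he_h,\qquad y>\pi_1>\dots>\pi_h,\qquad e_j\le z,$$
with $e_j\pi_{j+1}>z$ for $j<h$, so that $h\le22$. The primes of $e_j$ lie between $\pi_{j+1}$ and $\pi_j$, where $\pi_{h+1}=1$. Thus $m$ is replaced by a free variable $l$ and boundedly many {\sl pieces} $\pi_j,e_j\le y$.

Suppose some of the variables of $g$ have been opened. A {\sl limit configuration} of $g$ is a limit, as $x\to\infty$, of the vectors of sizes of all the resulting variables, taken over tuples which occur in $g(n)$ for some $x<n\le2x$. We delete the zero entries, and we mark the free variables $l$ as smooth.

\smallskip
{\bf Lemma 3.1:} {\sl Let $g$ be a sieve sum which has a prime variable, or in which every variable has been opened. If no limit configuration of $g$ is critical, then $g$ is well distributed.}

\smallskip
{\bf Proof:} Let $z^{-1/2}\le\Delta\le1$. Confine each variable to an interval $((1+\Delta)^{j-1},(1+\Delta)^j]$. Keep one of the resulting boxes if it contains a tuple occurring in $g$, and if no two primes which are compared with each other share an interval. On such a box drop all conditions on sizes, including $x<n\le2x$. Where a prime variable bounds the prime factors of another variable, replace it by that end point of its interval which strengthens the restriction. The variables are now independent.

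These changes affect only integers $n\asymp x$ of two kinds, each with weight $x^{o(1)}$.

Those of the first kind have a divisor within a factor $1+O(\Delta)$ of one of finitely many thresholds $U\ge z$. The class $a$ contains $O(\Delta x/q)$ of them. To see this, fix the divisor and count the cofactors if $U\le x/q$. Otherwise fix the cofactor and count the divisors, noting that $\Delta U\ge q$.

Those of the second kind are divisible by some $pp'$ with $1/\Delta\le p\le p'\le(1+\Delta)p$ and $p'\le 2Q^{1/2}$. The class contains $O(\Delta x(\log x)/q)$ of them.

Both bounds also hold with $q=1$. Moreover, the integers with $(n,q)>1$ contribute $O(x/z)$ to the sum on the right of \eqref{wd}.

On a box, the sum twisted by $\chi$ is a product $\prod_iF_i(\chi)$ of boundedly many character sums. We claim that, for some $\kappa_0>0$ independent of $\Delta$ and of the box,
\begin{equation}\label{claim}
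\sum_{\chi\ne\chi_0}\prod_i|F_i(\chi)|\ll x^{1-\kappa_0}.
\end{equation}
There are $(\Delta^{-1}\log x)^{O(1)}$ boxes. Hence \eqref{wd} follows from \eqref{claim} and orthogonality, on taking $\Delta=x^{-\kappa_1}$ with $\kappa_1$ small.

Suppose \eqref{claim} fails. Then there is a sequence of moduli and boxes, with $x\to\infty$, along which the sum is at least $x^{1-o(1)}$. Discard the characters for which some $|F_i|<Q^{-10}$, and sort the others dyadically by the values $|F_i|$. After passing to a subsequence, the sizes tend to limits $\alpha_i$, and there is a set of $Q^{r+o(1)}$ non-principal characters on which
$$|F_i(\chi)|=Q^{\alpha_i-d_i+o(1)},\qquad d_i\ge0,\qquad \sum d_i\le r\le1 .$$
By hypothesis, Lemma A2 applies to some factor with $\alpha_i>0$. It gives $d_i\ge\alpha_i/20$, so $r>0$. Put $\delta_i=2d_i/r$, so that $\sum\delta_i\le2$.

Let $S$ be a collection with $\delta(S)<1$. Apply Lemma A3 to the product of the $F_i$ over $S$, after cutting it into $O(1)$ dyadic parts. The term $N^2V^{-2}$ there equals $Q^{r\delta(S)+o(1)}$, which is too small to account for $Q^r$ characters. The other terms therefore give \eqref{M}, \eqref{H} and \eqref{GM}. The last bound of Lemma A3 gives \eqref{F}.

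Finally, delete the factors of size zero and increase one $\delta_i$ until $\sum\delta_i=2$. All four conditions survive. We have found a critical limit configuration, which is a contradiction.

\section{\bf Two blocks and some light factors}

In this section we fix a critical configuration, together with its numbers $r$ and $\delta_i$. Every $\delta_i$ is positive, for otherwise many copies of one factor would violate \eqref{M}.

We call a factor {\sl light} if its size is at most $\gamma$. We call a set of factors a {\sl block} if it satisfies the inequality \eqref{M}, whatever the value of $\delta$ on it. Any set with $\delta<1$ is a block. So are the following:

(a) any set of total size at most $1$;

(b) any set of at most two factors, each of which is smooth or has size at most $1/2$.

\noindent Case (a) is trivial when $\delta\ge1$. For (b), note that a factor of size at most $1/2$ also satisfies \eqref{F}. This is trivial if $2\delta_i\ge1$, and otherwise it is \eqref{M} for two copies of the factor.

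\smallskip
{\bf Lemma 4.1:} {\sl If $\delta(S)=1-u$ with $u>0$, then
\begin{equation}\label{gap}
1-\alpha(S)\ge\min\Bigl\{\frac16,\ \frac u{2-2u}\Bigr\}.
\end{equation}
Suppose a factor has size $c$ and has $\delta_i=\theta\le1/4$. Let $k$ be the largest integer with $k\theta<1$, and put $t_0=\theta/(2-2\theta)$. Then
\begin{equation}\label{power}
c\le\frac3{2k}-\frac1{2k^2\theta},\qquad c\le 2t_0(1-t_0).
\end{equation}}

{\bf Proof:} Suppose $t=1-\alpha(S)<1/6$. By \eqref{M} we have $r\le t/u$. By \eqref{GM} we have $1-t\le\frac12+r(1-2u)$, which forces $u<1/2$. Eliminating $r$ gives $t\ge u/(2-2u)$. This proves \eqref{gap}.

Now let $S$ consist of $k$ copies of the given factor. Then $u=1-k\theta\le\theta\le1/4$, so the minimum in \eqref{gap} is its second term. This gives the first bound in \eqref{power}, which can also be written as $c/\theta\le(2-3u)/(2(1-u)^2)$. The right side increases for $u\le1/3$. Replacing $u$ by $\theta$ gives the second bound.

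\smallskip
{\bf Lemma 4.2:} {\sl The factors cannot be partitioned into a block $A$, a single light factor, and a set $B$ with $\delta(B)<1$.}

\smallskip
{\bf Proof:} Suppose they can. Let the light factor have size $c$ and $\delta_i=\theta$. Put $t=1-\alpha(A)$ and $t'=1-\alpha(B)$, so that $t+t'=c-\eta<1/7$. We first show that
\begin{equation}\label{cross}
c-\eta\ge\frac{\theta}{2-\theta}.
\end{equation}

Suppose $\delta(A)=1-u<1$. Then $\delta(B)=1-u'$ with $u+u'=\theta$. Both $t$ and $t'$ are positive by \eqref{M}, so both are less than $1/6$. Now \eqref{cross} follows from \eqref{gap} and the convexity of $u/(2-2u)$.

Suppose instead that $\delta(A)=1+v$ with $v\ge0$. Then $t\ge-rv$ because $A$ is a block, and $\delta(B)=1-\theta-v$. Applying \eqref{M} and \eqref{H} to $B$, we find
$$c-\eta\ge t'-rv\ge\max\{r\theta,\ \tfrac12-r+\tfrac32r\theta\}.$$
This forces $\theta<2/3$, and eliminating $r$ gives \eqref{cross} again.

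Put $y=\theta/(2-\theta)$. By \eqref{cross} we have $y<1/7$, so $\theta<1/4$, and \eqref{power} holds with some $k\ge4$. Since $1/\theta=(1+y)/(2y)$, we obtain
$$\eta\le c-y\le\frac3{2k}-\frac1{4k^2}-\Bigl(\frac1{4k^2y}+y\Bigr)\le\frac1{2k}-\frac1{4k^2}\le\frac7{64}.$$
This contradicts $\eta=0.11$.

\smallskip
For $0<c\le\gamma$ we define
\begin{equation}\label{ls}
\lambda(c)=\tfrac12\bigl(1+\sqrt{1-2c}\,\bigr),\qquad s(c)=2\lambda(c)+2c-L .
\end{equation}
With $\xi=\sqrt{1-2c}$ we have $s(c)=\xi-\xi^2-\eta$. The function $\lambda$ decreases and satisfies $5/6<\lambda(c)\le1-c/2$. The function $s$ increases, and $s(\gamma)<0.0988$.

\smallskip
{\bf Proposition 4.3:} {\sl Suppose the factors are partitioned into two blocks $A$, $B$ and light factors of sizes $c=c_1\ge\dots\ge c_m$. Then $m\ge2$, and there are positive integers $i,j$ with $i+j=m$ such that
\begin{equation}\label{main}
\alpha(A)\le\lambda(c)-(i-1)c,\qquad \alpha(B)\le\lambda(c)-(j-1)c .
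\end{equation}
Consequently
\begin{equation}\label{cons}
\sum_{t\le m}(c-c_t)\le s(c),\qquad c_m\ge\eta,\qquad c>\tfrac{15}{128},\qquad \lambda(c)<\tfrac{15}{16}.
\end{equation}}

{\bf Proof:} If $m=0$, then adding \eqref{M} for $A$ and for $B$ gives $L\le2$. So $m\ge1$. If $\delta(A)\ge1$, then $A$, one light factor and all the remaining factors contradict Lemma 4.2. Hence $\delta(A)<1$, and likewise $\delta(B)<1$.

Add the $m$ light factors to $A$ one at a time, in any order. The final value of $\delta$ is $2-\delta(B)>1$. Consider the first factor which brings $\delta$ to $1$ or more. What precedes it is a block. If it brought $\delta$ beyond $1$, then all that remains would have $\delta<1$, contrary to Lemma 4.2. So, for every order, $\delta$ takes the value $1$ exactly.

In particular, there is a nonempty proper subset $X$ of the $m$ light factors with $\delta(A)+\delta(X)=1$. Take $b\in X$ and a light factor $b'\notin X$. Use an order which begins with $X\setminus\{b\}$, then $b'$, then $b$. The value of $\delta$ is less than $1$ before $b'$ is added, and greater than $1$ after $b$ is added. It must equal $1$ in between, so $\delta_b=\delta_{b'}$. Thus all $m$ factors have the same value $\delta_b=\theta$, and
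$$\delta(A)=1-i\theta,\qquad\delta(B)=1-j\theta,\qquad i=|X|,\quad j=m-i .$$

Let $S$ consist of $A$ and $i-1$ copies of the factor of size $c$. Then $\delta(S)=1-\theta$. If $\theta>1/4$, then \eqref{gap} gives $\alpha(S)\le5/6<\lambda(c)$. If $\theta\le1/4$, it gives $\alpha(S)\le1-t_0$. Here $1-t_0\le\lambda(c)$ by \eqref{power}, because $\lambda(c)$ is the larger root of $2\lambda(1-\lambda)=c$. The same argument applies to $B$, and this proves \eqref{main}.

Adding the two inequalities \eqref{main} gives the first assertion of \eqref{cons}. It follows that $c_m\ge c-s(c)=L-c-2\lambda(c)\ge\eta$. It also follows that $s(c)\ge0$. Since $s(15/128)=7/64-\eta<0$ and $\lambda(15/128)=15/16$, the last two assertions hold.

\smallskip
{\bf Corollary 4.4:} {\sl The function $G$ is well distributed.}

\smallskip
{\bf Proof:} Open every variable in $Y_z^{*k}$, where $k\le4$. In a limit configuration the smooth factors form two blocks of type (b). All the other factors have size at most $1/10<\eta$. By Proposition 4.3 the configuration is not critical, so Lemma 3.1 applies.

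\section{\bf Quintets with a light prime}

The function $G_0$ counts the factorizations $n=pm_1m_2m_3m_4$ in which $z\le p<Z$ and each $m_i>1$ is free of primes below $p$. We write $c=\|p\|$, and we call a variable {\sl long} if it exceeds $Q^{1/2}$.

Let $\cB_1$ be the set of vectors $(c,\beta_1,\dots,\beta_4)$ of nonnegative numbers, of total $L$ and with $1/10\le c\le\gamma$, which have the following property. After $c$ is subtracted from a suitable one of the $\beta_i$, the sum of any two of the four numbers is at most $\lambda(c)$. This set is compact. Let $\cU_1$ be a finite union of open boxes which contains it. We drop from $G_0$ the factorizations whose vector of sizes lies in $\cU_1$.

In each remaining term let $m$ be the product of the long variables. Buchstab's identity gives
\begin{equation}\label{buch}
\rho(m,p)=\rho(m,z)-\sum_{p_2\mid m,\ z\le p_2<p}\rho(m/p_2,p_2).
\end{equation}
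In the last sum, divide $p_2$ out of the variable which contains it. Then apply \eqref{buch} again, with $p_2$ in place of $p$, to the product of those variables which are still long. This produces a third prime $p_3<p_2$, which we also divide out. For squarefree $n$ we obtain
$$G_0\ge G^{(1)}-G^{(2)}+G^{(3)} .$$
Here $G^{(k)}$ is a finite sum of sieve sums with $k$ prime variables and four further variables. In $G^{(1)}$ and $G^{(2)}$ the long variables are sifted only up to $z$.

We open the long variables and no others. Each of the four further variables then supplies at most one factor which is smooth or has size at most $1/2$. We call these factors {\sl special}. Any way of pairing the four variables gives two blocks of type (b). The remaining factors are light, and none is larger than $c$.

In $G^{(1)}$ at most one of these remaining factors has size above $1/10$. By Proposition 4.3, no limit configuration is critical.

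In a critical limit configuration of $G^{(2)}$, the remaining factors must be just $p$ and $p_2$. So $i=j=1$ in \eqref{main}, and any two special factors have total size at most $\lambda(c)$. The sizes of the original variables $m_1,\dots,m_4$ are those of the special factors, except that one of them is increased by $\|p_2\|\le c$. Their vector therefore lies in $\cB_1$, and this has been excluded. Hence $G^{(1)}$ and $G^{(2)}$ are well distributed.

In $G^{(3)}$ let $c\ge c_2\ge c_3$ be the sizes of the three primes, and let $\beta_1,\dots,\beta_4$ now be the sizes of the four further variables. Suppose a limit configuration is critical. Apply \eqref{main} to each of the three pairings, and put each piece back into the variable from which it came. A piece has size at most $c$. We therefore obtain integers $n_{ij}=n_{ji}$, of either sign, such that
\begin{equation}\label{lat}
\beta_i+\beta_j\le\lambda(c)-n_{ij}c,\qquad n_{12}+n_{34}=n_{13}+n_{24}=n_{14}+n_{23}=1 .
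\end{equation}
Let $\cB_2$ be the compact set of vectors $(c,c_2,c_3,\beta_1,\dots,\beta_4)$ of nonnegative numbers, of total $L$ and with $\gamma\ge c\ge c_2\ge c_3\ge1/10$, for which such integers exist. Cover it by a finite union $\cU_2$ of open boxes, and drop from $G^{(3)}$ the terms whose sizes lie in $\cU_2$. What is left is well distributed.

Let $E_1$ be the mass of the terms of $G_0$ with sizes in $\cB_1$. Let $E_2$ be the mass of the terms of $G^{(3)}$ with sizes in $\cB_2$. By Lemma A4 these masses are integrals of bounded functions. The boxes can thus be chosen so that the dropped terms have masses as close to $E_1$ and $E_2$ as we please. We have arrived at the following result.

\smallskip
{\bf Lemma 5.1:} {\sl For every $\varepsilon>0$ there is a well distributed function $g_0$, with $g_0\le G_0$ on squarefree numbers, such that $\mm(G_0-g_0)\le E_1+E_2+\varepsilon$.}

\section{\bf Quintets with no light prime}

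On squarefree numbers, $G_1$ is supported on the products of $k=5,6,7,8$ primes, all at least $Z$. On these it takes the values
\begin{equation}\label{vals}
s_4(k-1)=24,\ 240,\ 1560,\ 8400 .
\end{equation}
Its mass is a little more than $1$, so we cannot afford to drop all of it.

In this section $p_1,\dots,p_4$ denote primes with $Z\le p_1<p_2<p_3<p_4$. We write $\alpha_i=\|p_i\|$ and $T=\alpha_1+\alpha_2+\alpha_3$. Define
\begin{align*}
G'(n)&=16\sum_{\substack{p_1p_2p_3p_4m=n\\ T\le1,\ \alpha_4\le1/2}}\rho(m,Z),\\
G''(n)&=8\sum_{\substack{p_1p_2p_3m_1m_2=n\\ 15/16\le T\le1,\ m_1,m_2>Q^{1/2}}}\rho(m_1m_2,Z).
\end{align*}
Note that $m>Q^{0.61}$ in $G'$.

\smallskip
{\bf Lemma 6.1:} {\sl For squarefree $n$ with $x<n\le2x$ we have $G'(n)+G''(n)\le G_1(n)$.}

\smallskip
{\bf Proof:} Regard $m_1,m_2$ as unordered, so that every term has weight $16$. Each term is then a partition of the $k$ primes of $n$ into five parts. Different terms give different partitions, since $p_1,p_2,p_3$ are the three smallest parts, while $G'$ has one long part and $G''$ has two. For $k=5$ and $k=6$ there are only $1$ and $15$ partitions respectively, so \eqref{vals} settles these cases.

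In $G''$ we have $\|m_1m_2\|\le L-15/16+o(1)<1/2+3\gamma$. So each of $m_1,m_2$ has at most two prime factors. For $k=8$ only $G'$ contributes, and it has at most $\binom84=70$ terms.

For $k=7$, the sum $G'$ has at most $\binom74=35$ terms. Any two triples of primes with $T\ge15/16$ must intersect, because $15/8+\gamma>L$. By the Erd\H os--Ko--Rado theorem there are at most $\binom62=15$ such triples. Each gives at most three terms of $G''$. Finally, $16(35+45)<1560$.

\smallskip
The sum $G''$ is well distributed as it stands. Indeed, open $m_1$ and $m_2$. Then $A=\{p_1,p_2,p_3\}$ is a block of type (a), the smooth factors form a block of type (b), and all the pieces are light. Proposition 4.3 would give $T<15/16$ in a critical limit configuration, and this is excluded.

In $G'$ we insert
$$\rho(m,Z)=\rho(m,z)-\sum_{\substack{p\mid m\\ z\le p<Z}}\rho(m/p,z)+\sum_{\substack{pp'\mid m\\ z\le p'<p<Z}}\rho(m/pp',p'),$$
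and we open the cofactor in each of the three terms. The blocks are $A=\{p_1,p_2,p_3\}$ and the set $B$ formed by $p_4$ and the smooth factor. In the first two terms at most one other factor has size above $1/10$. These two terms are therefore well distributed.

In the third term put $c=\|p\|$, $c'=\|p'\|$ and $\sigma=s(c)-(c-c')$. The two inequalities \eqref{main} have total slack $s(c)-\sum(c-c_t)\le\sigma$. So a critical limit configuration satisfies
\begin{equation}\label{tie}
0\le\lambda(c)-(i-1)c-T\le\sigma\qquad\text{for some integer } i\ge1 .
\end{equation}
Let $E_3$ be the mass of the part of the third term which satisfies \eqref{tie}. We drop that part, together with a small neighbourhood, as in Section 5. This yields the next result.

\smallskip
{\bf Lemma 6.2:} {\sl For every $\varepsilon>0$ there is a well distributed function $g_1$, with $g_1\le G_1$ on squarefree numbers in $(x,2x]$, such that $\mm(g_1)\ge\mm(G')+\mm(G'')-E_3-\varepsilon$.}

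\section{\bf Six estimations of mass}

We use Lemma A4 throughout. Put $\omega_0=0.5672$. Then a variable of size $\beta$, sifted up to $Q^y$, has density at most $\max\{1/\beta,\ \omega_0/y\}$.

\medskip
7.1 \, {\bf The mass of $G_1$:}
\smallskip

Put $u=L/\gamma$. For $5\le k\le8$ put $A=u-k$ and $\Pi=\prod_{i\le k}(1+At_i)$, where $(t_1,\dots,t_k)$ is uniformly distributed on the simplex $t_i\ge0$, $\sum t_i=1$. The products of $k$ primes contribute to $\mm(G_1)$ the amount
$$s_4(k-1)\,\frac{uA^{k-1}}{k!\,(k-1)!}\,\EE(1/\Pi).$$
Let $M=\EE\Pi$. We have $\Pi\ge1+A$ and
$$\frac1\Pi=\frac1M-\frac{\Pi-M}{M^2}+\frac{(\Pi-M)^2}{M^2\Pi},\quad\text{so}\quad \EE(1/\Pi)\le\frac1M+\frac{\EE\Pi^2-M^2}{M^2(1+A)}.$$
By Dirichlet's integral, $M$ and $\EE\Pi^2$ are obtained from the polynomials $(1+X)^k$ and $(1+2X+2X^2)^k$ on replacing $X^j$ by $A^j(k-1)!/(k-1+j)!$. We find:
\[
\begin{array}{c|ccccc}
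k&A&M&\EE\Pi^2&\EE(1/\Pi)&\text{contribution}\\ \hline
5&3.34652&10.26530&107.06985&<0.10112&<0.8822\\
6&2.34652&6.24707&39.25809&<0.16186&<0.2670
\end{array}
\]
For $k=7,8$ the bound $\Pi\ge1+A$ alone gives less than $0.0092$ in total. Hence
\begin{equation}\label{mG1}
\mm(G_1)<1.159 .
\end{equation}

\medskip
7.2 \, {\bf The masses of $G'$ and $G''$:}
\smallskip

Let $\cP$ be the polytope $\gamma\le\alpha_1\le\dots\le\alpha_4\le1/2$, $T\le1$. In $G'$ we have $\|m\|/\gamma>2.41$, so
$$\mm(G')\ge16L\,\frac{0.557}{\gamma}\int_{\cP}\frac{d\alpha}{\alpha_1\alpha_2\alpha_3\alpha_4}.$$
Put $b=1-3\gamma=0.2416$. The vector $(\alpha_1-\gamma,\alpha_2-\gamma,\alpha_3-\gamma)$ runs over the tetrahedron with vertices $0$, $(0,0,b)$, $(0,\frac b2,\frac b2)$, $(\frac b3,\frac b3,\frac b3)$, and $\alpha_4$ runs from $\alpha_3$ to $1/2$. Therefore $\cP$ has volume
$$\frac{b^3}{36}\Bigl(\frac12-\gamma-\frac{11b}{24}\Bigr)>5.345\cdot10^{-5}.$$
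The coordinates of its centroid are less than $0.2739$, $0.3036$, $0.3524$ and $0.4262$. The integrand is convex, so Jensen's inequality gives
\begin{equation}\label{mGp}
\mm(G')>0.318 .
\end{equation}

For given $T$, the ordered triples $(\alpha_1,\alpha_2,\alpha_3)$ fill an area $(T-3\gamma)^2/12$, and $\alpha_1\alpha_2\alpha_3\le(T/3)^3$. In $G''$ the size of $m_1$ runs over an interval of length $L-1-T$. Each of $m_1,m_2$ has density at least $1/(2\gamma)$. Hence
\begin{equation}\label{mGpp}
\mm(G'')\ge\frac{9L}{2\gamma^2}\int_{15/16}^1\frac{(T-3\gamma)^2(L-1-T)}{T^3}\,dT>0.059 .
\end{equation}
Indeed, the integrand is log-concave, and it exceeds $0.00642$ at both end points.

\medskip
7.3 \, {\bf The three losses:}
\smallskip

We abbreviate $\lambda=\lambda(c)$ and $s=s(c)$. Only the range $s\ge0$ matters, and there $15/128<c\le\gamma$. In terms of $\xi=\sqrt{1-2c}$ we have
$$\lambda+s=0.39+\tfrac32\xi-\xi^2\le0.9525,$$
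$$0.71(c-0.109)-s=0.645\xi^2-\xi+0.38761>0 .$$
Put $v=1-0.109/c$. The second inequality shows that, on any subinterval of our range,
\begin{equation}\label{int}
\int s^kc^{-k-2}\,dc\le\frac{0.71^k}{0.109(k+1)}\,[v^{k+1}],
\end{equation}
where the bracket denotes the increment over the subinterval.

The ratio $s/c$ increases, because $s$ is concave and $\gamma s'(\gamma)>s(\gamma)$. Hence $cD(c)$ increases, where
$$D=D(c)=\max\Bigl\{\frac1{1/2-c},\ \frac{\omega_0}{c-s}\Bigr\}.$$
Also, for a weight on $0\le w\le s$ under which $w$ has mean $s/3$, the bound $c/(c-w)\le1+w/(c-s)$ shows that
\begin{equation}\label{chord}
\text{the mean of }\frac c{c-w}\text{ is at most }1+\frac s{3(c-s)}<1.22 .
\end{equation}

We cut the range into five intervals, whose right end points head the following table. On the first interval we measure increments from $v=0$. The last row is justified below.
\[
\begin{array}{c|ccccc}
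c&0.137&0.159&0.191&0.219&0.2528\\ \hline
v^3&0.00854&0.03110&0.07913&0.12672&0.18405\\
v^4& & & &0.06365&0.10470\\
v^6&0.000073&0.000967&0.006262&0.016058&0.033876\\
cD\le&0.643&0.721&0.816&0.879&1.023\\
N\le&584&176&76&24&8
\end{array}
\]

{\sl The first loss.} In $\cB_1$ there are four choices of the index. Suppose $c$ is subtracted from $\beta_1$. The resulting four numbers have total $2\lambda-s$, so each sum of two of them lies in $[\lambda-s,\lambda]$. Three of these sums serve as coordinates, with Jacobian $2$, and so the region has volume $s^3/2$.

Each of the four numbers is at least $\lambda/2-s$, which exceeds $c$. In particular $\beta_1>2c$. Moreover, at most one of the four is less than $(\lambda-s)/2$. The product of the four densities is thus at most $C(c)c^{-4}$, where
$$C(c)=\omega_0\max\Bigl\{\omega_0,\frac{2c}{\lambda-s}\Bigr\}^2\max\Bigl\{\omega_0,\frac{2c}{\lambda-2s}\Bigr\}.$$
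This function is nondecreasing, with $C(0.219)<0.112$ and $C(\gamma)<0.198$. By \eqref{int},
\begin{equation}\label{E1}
\begin{aligned}
E_1&\le2L\int C(c)s^3c^{-5}dc\\
&\le3.465\,(0.112\cdot0.06365+0.198\cdot0.04105)<0.053 .
\end{aligned}
\end{equation}

{\sl The second loss.} Put $w=(c-c_2)+(c-c_3)$, so that $\sum\beta_i=2\lambda-c-(s-w)$. For given integers $n_{ij}$, the conditions \eqref{lat} confine each sum $\beta_i+\beta_j$ to an interval of length $s-w$. Hence $w\le s$, and the $\beta_i$ fill a volume $(s-w)^3/2$.

Call a variable {\sl eligible} if $\beta_i\ge1/2-c$. The primes $p_2$ and $p_3$ were divided out of long variables, and those are eligible afterwards. Every other variable has size at least $c$. All four are sifted at least up to $p_3$, and $c_3\ge c-s$. So an eligible variable has density at most $D$, and any other has density at most $\max\{1/c,D\}\le16D/9$. If $h$ variables are eligible, there are at most $h^2$ choices for the origins of $p_2$ and $p_3$. The total density is therefore at most
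$$h^2(16/9)^{4-h}D^4\le16D^4 .$$

Let $N=N(c)$ be the number of systems $(n_{ij})$ which can occur. Suppose first that $c>0.219$. Then $\lambda<\min\{4c,1\}$, while $\beta_i+\beta_j\ge2\min\{c,1/2-c\}$. So every $n_{ij}$ is at most $1$, and hence is $0$ or $1$. This gives $N\le8$.

For $c\le0.219$ write $2n_{ij}=f_i+f_j$. The $f_i$ are integers of the same parity, with sum $2$. Adding the three inequalities \eqref{lat} which involve $\beta_i$, we get $2c\le2\beta_i\le\lambda+s-f_ic$. Thus $f_i\le0.9525/c-2$. On the first four intervals of the table this means $f_i\le F$, with $F=6,4,3,2$ respectively. The number of such vectors is $\binom{2F+2}3+\binom{2F}3$, which gives the last row of the table.

The measure $dc_2\,dc_3$ on $c_3\le c_2\le c$ projects to $\frac12w\,dw$, and $c_2c_3\ge c(c-w)$. The weight $w(s-w)^3$ has integral $s^5/20$ and mean $s/3$. By \eqref{chord} and \eqref{int},
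\begin{equation}\label{E2}
\begin{aligned}
E_2&\le L\int\frac{16ND^4}{c}\int_0^s\frac{w(s-w)^3}{4c(c-w)}\,dw\,dc\le\frac{1.22L}5\int N(cD)^4s^5c^{-7}dc\\
&\le0.1421\sum N(cD)^4[v^6]<0.1421\cdot0.527<0.075 ,
\end{aligned}
\end{equation}
where the sum runs over the five intervals.

{\sl The third loss.} Let $W(T)\,dT$ be the image of the measure $d\alpha/(\alpha_1\alpha_2\alpha_3\alpha_4)$ on $\cP$. We have $\alpha_1\alpha_2\alpha_3\ge\gamma^2(T-2\gamma)$ and $\alpha_3\ge T/3$. Hence, for $3\gamma\le T\le15/16$,
$$W(T)\le\frac{(T-3\gamma)^2}{12\gamma^2(T-2\gamma)}\log\frac3{2T}\le0.255\,(T-3\gamma).$$
For the last step, note that $\frac{T-3\gamma}{T-2\gamma}\log\frac3{2T}$ increases in this range.

Since $\lambda-3\gamma\le b-c/2$, only $i=1$ and $i=2$ can occur in \eqref{tie}. The set of $T$ satisfying \eqref{tie} therefore has $W$-measure at most
$$0.255\,\sigma\max\{b-\tfrac c2,\ 2b-2c\}\le0.255\,\sigma\,\frac{b^2}{2c}<0.255\cdot0.03\,\frac\sigma c .$$
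The cofactor $m/pp'$ has size at least $L-\lambda-\frac12-2c=\frac12-c+\frac12(\eta-s)$, which exceeds $\frac12-c$. Also $c'\ge c-s$. So the cofactor has density at most $D$. By \eqref{chord} with $w=c-c'$, we have $\int\sigma\,dc'/c'\le1.22s^2/(2c)$. Hence
\begin{equation}\label{E3}
\begin{aligned}
E_3&\le16L\cdot0.255\cdot0.03\cdot0.61\int(cD)s^2c^{-4}dc\\
&\le0.243\sum(cD)[v^3]<0.243\cdot0.162<0.040 .
\end{aligned}
\end{equation}

\section{\bf The least prime}

Take $g_0$ and $g_1$ from Lemmas 5.1 and 6.2 with $\varepsilon=0.002$, and put $g=G+g_0+g_1$. By these lemmas and Corollary 4.4, the function $g$ is well distributed. By \eqref{mG1}, \eqref{mGp}, \eqref{mGpp}, \eqref{E1}, \eqref{E2} and \eqref{E3}, its mass satisfies
$$\mm(g)\ge1-1.159+0.318+0.059-0.053-0.075-0.040-0.004=0.046 .$$
Thus \eqref{goal} holds.

By Lemma 2.1, $g(n)\le{\bf 1}_{n\ {\rm prime}}$ for squarefree $n$ in $(x,2x]$. The other integers in the support of $g$ are divisible by the square of a prime $p\ge z$. Our class contains only $O(x/(qz)+x^{1/2})$ of these, and this is absorbed by the error term of \eqref{wd}. Since $q\le Q$ means $x\ge q^{2.11}$, we have proved the following.

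\smallskip
{\bf Theorem 8.1:} {\sl There is an absolute constant $x_0$ such that, for all coprime $a$, $q$ and all $x\ge\max\{x_0,q^{2.11}\}$,
$$\pi(2x;q,a)-\pi(x;q,a)\ge\frac{x}{25\,\vp(q)\log x}.$$
In particular, $p_{\min}(q,a)\ll q^{2.11}$ with an absolute implied constant.}

\smallskip
{\bf Remarks:} The zero-free half-plane entered only to show that $r>0$ in Lemma 3.1. Any fixed half-plane ${\rm Re}\,s>1-\delta$ would give the same exponent.

The argument stops just below $2.11$. With total size $135/64=2.109375$, take nine factors of size $15/64$, with every $\delta_i=2/9$ and with $r=9/16$. These satisfy \eqref{M}--\eqref{GM}, and they can be divided as four, one and four. So Lemma 4.2 fails at that point. To go further one needs either stronger large value estimates or a description of the critical configurations which contain such factors. The exponent $2+\varepsilon$ remains open.

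\medskip
\begin{center}{\bf Appendix}\end{center}
\medskip

Here we collect the outside results which we have used. Throughout, $q\le Q$.

\smallskip
{\bf Lemma A1} ([O, Theorem 1.1]){\bf :} {\sl No Dirichlet $L$-function has a zero with ${\rm Re}\,s>7/8$.}

\smallskip
{\bf Lemma A2:} {\sl Let $\chi$ be a non-principal character modulo $q$, and let $I\subset[1,N]$ be an interval, with $N\le Q^3$. Let $a_n$ be the constant $1$, or the indicator of the primes, or the restriction of $\mu(n)$ to the integers whose prime factors all lie in a given interval. Then
$$\sum_{n\in I}a_n\chi(n)\ll N^{19/20}Q^{o(1)}.$$}

{\bf Proof:} Lemma A1 and the explicit formula give
$$\sum_{p\le y}\chi(p)p^{-it}\log p\ll y^{7/8}(\log Q)^2\qquad(y\le Q^3,\ |t|\le Q^4).$$
This settles the case of the primes. Now let $J\subset[1,Q^3]$ be an interval, and let ${\rm Re}\,s\ge19/20$ and $|{\rm Im}\,s|\le Q^4$. Estimate trivially for $p\le(\log Q)^{16}$, and use partial summation for larger $p$. This gives $\sum_{p\in J}\chi(p)p^{-s}\ll(\log Q)^{4/5}$. Hence
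$$\prod_{p\in J}\bigl(1-\chi(p)p^{-s}\bigr)^{\pm1}\ll Q^{o(1)} .$$
The other two cases follow from Perron's formula, truncated at height $Q^4$, on moving the line of integration to ${\rm Re}\,s=19/20$.

\smallskip
{\bf Lemma A3:} {\sl Let $N\le Q^{O(1)}$ and $|a_n|\le Q^{o(1)}$. Suppose that $|\sum_{N<n\le2N}a_n\chi(n)|\ge V$ for $R$ non-principal characters modulo $q$. Then, apart from factors $Q^{o(1)}$,
\begin{align*}
R&\ll N^2V^{-2}+QNV^{-2},\\
R&\ll N^2V^{-2}+QN^4V^{-6},\\
R&\ll N^2V^{-2}+Q^{1/2}N^3V^{-4}\qquad\text{if }N\ge Q^{5/6}.
\end{align*}
If $a_n$ is the indicator of an interval, then also $R\ll Q^{1+o(1)}N^2V^{-4}$.}

\smallskip
{\bf Proof:} The first bound follows from orthogonality. The last follows from the fourth moment of character sums over an interval, due for general moduli to Cochrane and Shi [CS].

For the other two, put the condition $(n,q)=1$ into the coefficients and sort the characters by their conductor $q'\mid q$. The second bound is then Huxley's [Hu]; see also [CGL, Section 1]. Theorem 1.1 of [CGL], with $T=1$, states that for primitive characters modulo $q'$, for $|a_n|\le1$ and for $N\ge q'^{2/3}$,
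$$R\le q'^{o(1)}\bigl(N^2V^{-2}+(q'^{1/2}N^3+q'^{4/3}N^2+q'N^{12/5})V^{-4}\bigr).$$
When $q'\le Q\le N^{6/5}$, each of the three inner terms is at most $Q^{1/2}N^3$. This gives the third bound.

\smallskip
{\bf Lemma A4:} {\sl Let $g$ count factorizations into a fixed number of variables, each at least $z$. Suppose each variable is a prime or a sifted integer, and that the vector of sizes lies in a given region with boundary of measure zero. Then $\mm(g)$ is $L$ times the integral of the product of the densities over that region, taken in the hyperplane of total size $L$, with one coordinate omitted from the measure. A prime of size $\beta$ has density $1/\beta$. An integer of size $\beta$, sifted up to $Q^y$, has density $\omega(\beta/y)/y$, where $\omega$ is Buchstab's function. For $u\ge1$ we have
$$\tfrac12\le\omega(u)\le\max\{1/u,\ 0.5672\},$$
and $\omega(u)\ge0.557$ for $u\ge2.41$.}

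\smallskip
This is the standard consequence of the prime number theorem; see [H1, Chapter 1]. The bounds for $\omega$ follow from $u\omega(u)=1$ on $[1,2]$, from $u\omega(u)=1+\log(u-1)$ on $[2,3]$, and from $(u\omega(u))'=\omega(u-1)$.

\end{document}
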